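\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title[Proper domination]{Proper domination, anti-de Sitter 3-manifolds and quotients of $\SO_0(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G=\SO_0(n,1)$. We introduce proper domination, a weakening of strict domination, and prove that it characterizes the discrete subgroups of $G\times G$ that act properly discontinuously on $G$. No finiteness hypothesis is made. It follows that every anti-de Sitter $3$-manifold obtained in this way is Seifert fibered by timelike geodesics, and that quotients of $\PSL(2,\mathbb C)$ by finitely generated torsion-free groups are tame.

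We then prove a conjecture of Tholozan: if such a group is torsion-free and has finite covolume, then it is the graph of a strictly dominated representation of a lattice. In the anti-de Sitter case torsion is allowed. Finally, we answer a question of Gu\'eritaud and Kassel by constructing a proper action of a closed surface group on $\PSL(2,\mathbb C)$ for which strict domination fails.
\end{abstract}
\maketitle

\section{Introduction}
A discrete group of isometries of a pseudo-Riemannian symmetric space need not act properly. When it does, the usual tools for studying the quotient are missing, since there is no invariant distance and no thick-thin decomposition. Even for anti-de Sitter $3$-space, the structure theory has been limited to finitely generated groups, and it has not been known whether a group of finite covolume is finitely generated.

In this paper we give a structure theorem for all proper actions on the group manifolds $\SO_0(n,1)$, and use it to classify the quotients of finite volume.

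\subsection{On quotients of $\SO_0(n,1)$}
Let $n\ge2$, and let $G=\SO_0(n,1)$ be the group of orientation preserving isometries of $\HH^n$. A subgroup $\Gamma<G\times G$, with projections $j,\rho:\Gamma\to G$, acts on $G$ by
$$\gamma\cdot g=j(\gamma)\,g\,\rho(\gamma)^{-1}.$$
The action preserves the Killing metric and the Haar measure. For $n=2$ the space $G=\PSL(2,\R)$ is anti-de Sitter (AdS) $3$-space, and its timelike geodesics are the circles $\{g:gy=x\}$ with $x,y\in\HH^2$. For $n=3$ the space $G=\PSL(2,\mathbb C)$ is the model for holomorphic Riemannian $3$-manifolds of non-zero constant curvature.

One says that $j$ \emph{strictly dominates} $\rho$ if there is a $(j,\rho)$-equivariant map $\HH^n\to\HH^n$ with Lipschitz constant $<1$. Following the work of Kulkarni and Raymond \cite{KR}, Salein \cite{Sal} used this condition to construct proper actions. Kassel \cite{Ka2} proved that it is necessary when $n=2$ and $j$ is convex cocompact. The most general result is the following.

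\begin{thm}[Gu\'eritaud--Kassel, Theorem 1.8 in \cite{GK}]\label{GK}
Let $j$ be faithful, discrete and geometrically finite, and let $o\in\HH^n$. Then $j$ strictly dominates $\rho$ if and only if $d(o,j(\gamma)o)-d(o,\rho(\gamma)o)\to+\infty$ as $\gamma$ leaves finite subsets of $\Gamma$.
\end{thm}

Up to exchanging $j$ and $\rho$, the second condition is equivalent to properness of the action on $G$ \cite{Ka1}. Strictly dominated representations of closed surface groups are now well understood \cite{DT,GKW,T1}. For examples with $n=3,4$, see \cite{LL}.

\subsection{Recent work}
The proof of Theorem \ref{GK} goes through a maximally stretched geodesic lamination, and geometric finiteness supplies the compactness needed to find it. The theorem fails for infinitely generated groups \cite[Section 10]{GK}. Gu\'eritaud and Kassel ask whether it holds for finitely generated, geometrically infinite Kleinian groups \cite[Appendix C]{GK}. Tholozan computed the volume of the quotients in Theorem \ref{GK}, and conjectured that a proper action of finite covolume is always geometrically finite \cite[Section 1.1]{T2}. For general reductive homogeneous spaces, recent work on uniform properness and on fibrations has concentrated on compact quotients \cite{KT,KMT}.

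Our starting point is Sagman's paper \cite{Sag} on almost strict domination. He considers equivariant maps whose local Lipschitz constants are $<1$ on a domain of $\HH^2$ while the global constant may be $1$. Such a map fibers an open subset of AdS space by timelike geodesics \cite[Proposition 6.1]{Sag}. His maps are isometric along the boundary of the convex core, and the open subset is in general not the whole space. The second condition below rules out that behaviour.

\begin{defn}\label{def}
Let $X$ be a metric space. Denote by $o$ a base point in $\HH^n$ or in $X$. A map $f:\HH^n\to X$ is \emph{properly contracting} if
\begin{enumerate}
\item $\Lip(f|_B)<1$ for every bounded set $B\subset\HH^n$, and
\item $d(o,x)-d(o,f(x))\to+\infty$ as $x\to\infty$.
\end{enumerate}
We say that $j$ \emph{properly dominates} $\rho$ if there is a properly contracting $(j,\rho)$-equivariant map.
\end{defn}

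\subsection{Main theorems: proper actions}
\begin{thma}
A discrete subgroup $\Gamma<G\times G$ acts properly discontinuously on $G$ if and only if, up to exchanging the factors, $j$ properly dominates $\rho$.

In that case $j$ has finite kernel and discrete image. For any properly contracting equivariant map $f$, the sets $\{g\in G:g f(x)=x\}$ are the fibers of a $\Gamma$-equivariant $\SO(n)$-bundle $G\to\HH^n$.
\end{thma}

The map $f$ is constructed more generally when $\rho$ acts on a Hadamard manifold of curvature $\le-1$ (Theorem \ref{general}). When $j$ is cocompact, condition (1) already gives strict domination, so we also obtain a short new proof of Theorem \ref{GK} in that case.

\begin{cor}\label{cor}
Let $\Gamma<G\times G$ act freely and properly discontinuously on $G$.
\begin{enumerate}
\item If $n=2$, the AdS $3$-manifold $\Gamma\backslash G$ is Seifert fibered by timelike geodesics.
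\item If $n=3$ and $\Gamma$ is finitely generated and torsion-free, then $\Gamma\backslash G$ is homeomorphic to the interior of a compact manifold with boundary.
\end{enumerate}
\end{cor}

Here is the idea of the proof. Properness says that the orbit map $j(\gamma)o\mapsto\rho(\gamma)o$ is contracting on all but finitely many orbits of pairs. We prove a version of Kirszbraun's extension theorem with obstacles, which keep the extension close to the orbit map and force condition (2). With this a priori bound, only finitely many group elements can obstruct an equivariant extension over a compact set. We avoid them using residual finiteness, and then average.

\subsection{Main theorems: finite volume}
Our second theorem proves Tholozan's conjecture.

\begin{thmb}
Let $\Gamma<G\times G$ act properly discontinuously on $G$, with the factors ordered as in Theorem A. Assume that $\Gamma$ is torsion-free or that $n=2$. Then $\Gamma\backslash G$ has finite volume if and only if $j(\Gamma)$ is a lattice in $G$. In that case $\Gamma$ is finitely generated and $j$ strictly dominates $\rho$.
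\end{thmb}

The volume of $\Gamma\backslash G$ is proportional to the integral of $1+(-1)^nJ$ over $j(\Gamma)\backslash\HH^n$, where $J$ is the Jacobian of $f$. The integrand vanishes where $f$ is an isometry of the appropriate orientation. So the integral could converge over a base of infinite volume, with $f$ asymptotically isometric. We show that $f$ would then lose only a bounded amount of distance along some geodesic ray, contradicting condition (2). The difficulty is that the integral gives little control on $f$ in the thin part. For $n\ge3$ we find a ray that escapes while avoiding the deep thin part. For $n=2$ there may be no such ray, and we estimate the loss across long collars.

\subsection{Main theorems: degenerate surface groups}
The last theorem answers the question of Gu\'eritaud and Kassel. It shows that proper domination cannot be improved to strict domination in Theorem A, even for surface groups.

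\begin{thmc}
Let $\Gamma$ be the fundamental group of a closed oriented surface of genus at least $2$. There are representations $j,\rho:\Gamma\to\PSL(2,\mathbb C)$, with $j$ discrete, faithful and doubly degenerate, such that $\Gamma$ acts properly discontinuously on $\PSL(2,\mathbb C)$ but neither representation strictly dominates the other.
\end{thmc}

\subsection{Future work}
Two cases are left open.
\begin{enumerate}
\item For $n\ge3$, Theorem B does not cover groups with no torsion-free subgroup of finite index. Only Proposition \ref{ray} would need to be extended.
\item We treat quotients of $\PSL(2,\R)$, and hence of its finite covers. Non-compact complete AdS $3$-manifolds of infinite level, in the sense of \cite{KR}, are not considered.
\end{enumerate}

\subsection{Outline}
\begin{itemize}
\item Section 2 contains background on properness, fibrations and volume.
\item In Section 3 we construct properly contracting maps and prove Theorem A.
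\item In Section 4 we bound the distance lost by a $1$-Lipschitz map in terms of the volume it loses.
\item In Section 5 we choose the geodesic rays and prove Theorem B.
\item Section 6 is devoted to Theorem C.
\end{itemize}

\section{Preliminaries}
\subsection{Notation}
For points of $\HH^n$ or of a Hadamard manifold $X$ we write $[x,y]=\cosh d(x,y)$. For an isometry $g$ we write $\mu(g)=d(o,go)$. The letter $C$ denotes a positive constant that may change from line to line.

In the hyperboloid model of $\HH^n$, the bracket is the restriction of the bilinear form $[u,v]=u_0v_0-u_1v_1-\dots-u_nv_n$. For $u$ in the open future cone put $|u|=[u,u]^{1/2}$. For $u,v$ in this cone and $x\in\HH^n$,
\begin{equation}\label{reverse}
[x,u]\ge|u|,\qquad |u+v|\ge|u|+|v|.
\end{equation}

Points $y_i\in X$ with weights $w_i>0$ such that $\sum w_i=1$ and $\sum w_id(o,y_i)^2<\infty$ have a barycenter, the minimizer of $\sum w_id(\cdot,y_i)^2$. It lies in every closed convex set containing the $y_i$. The barycenters of $(y_i)$ and $(y_i')$ are at distance at most $\sum w_id(y_i,y_i')$ \cite[Section 6]{St}. As in \cite{GK}, we use barycenters to average Lipschitz maps.

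\subsection{Proper actions}
The next lemma is due to Kassel \cite{Ka1}, and its first step is a case of the criterion of Benoist and Kobayashi \cite{Be,Ko}. We include a proof to make clear that no finiteness is used.

\begin{lem}\label{sign}
If $\Gamma<G\times G$ acts properly discontinuously on $G$, then up to exchanging the factors, $\nu(\gamma):=\mu(j(\gamma))-\mu(\rho(\gamma))\to+\infty$ as $\gamma$ leaves finite subsets of $\Gamma$.
\end{lem}
\begin{proof}
Take Cartan decompositions $j(\gamma)=kak'$ and $\rho(\gamma)=lbl'$. Then $\gamma\cdot(k'^{-1}l')=kab^{-1}l^{-1}$, and $\mu(ab^{-1})=|\nu(\gamma)|$. So properness gives $|\nu|\to\infty$. Note that $\nu(\gamma^{-1})=\nu(\gamma)$, and that multiplication by a fixed element on either side changes $\nu$ by a bounded amount.

A torsion linear group over $\R$ is relatively compact, by Schur's theorem. So either $\Gamma$ is finite, or it has an element $\alpha$ of infinite order. In the second case $\nu(\alpha^k)$ has constant sign for large $|k|$, say positive. Then $\nu(\gamma\alpha^k)\to+\infty$ as $|k|\to\infty$, for every $\gamma$. There are only finitely many $\gamma$ for which $\nu(\gamma)\nu(\gamma\alpha)\le0$. Hence $\nu>0$ on all but finitely many cosets $\gamma\langle\alpha\rangle$, and on all but finitely many elements of each remaining coset.
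\end{proof}

\subsection{Fibrations and volume}
The following adapts the fibration of \cite[Proposition 7.2]{GK} and \cite[Proposition 6.1]{Sag}, and the volume computation of \cite{T2}.

\begin{prop}\label{fib}
Let $f:\HH^n\to\HH^n$ be properly contracting and $(j,\rho)$-equivariant, with Jacobian $J$. For each $g\in G$, the map $g\circ f$ has a unique fixed point $\pi(g)$. The map $\pi:G\to\HH^n$ is a trivial $\SO(n)$-bundle, and $\pi(\gamma\cdot g)=j(\gamma)\pi(g)$. The image of Haar measure under $\pi$ is a constant multiple of $(1+(-1)^nJ)\,d\!\vol$.
\end{prop}
\begin{proof}
Let $g$ range over a compact set. By Definition \ref{def}(2), $d(o,gf(x))\le d(o,x)$ for $x$ outside a fixed ball. So all the maps $gf$ send some larger closed ball into itself. By (1) they are uniformly contracting there. The fixed point therefore exists and depends continuously on $g$, and it is unique by (1). Equivariance is immediate.

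Let $s:\HH^n\to G$ be smooth with $s(x)o=x$, and let $K=\SO(n)$ be the stabilizer of $o$. Then $(x,k)\mapsto g=s(x)\,k\,s(f(x))^{-1}$ is a locally Lipschitz homeomorphism $\HH^n\times K\to G$ that trivializes $\pi$. To compute its Jacobian over a point where $f$ is differentiable, we may assume that $x=f(x)=o$ and that $s$ is given by transvections. Then
$$dg\,g^{-1}=(I-k\,df)\,dx+dk\,k^{-1},$$
so the Jacobian is $\det(I-k\,df)>0$. This equals $\sum_p(-1)^p\operatorname{tr}(\Lambda^pk\,\Lambda^pdf)$. As $\Lambda^p\R^n$ has no non-zero $K$-invariant vector for $0<p<n$, its average over $K$ is $1+(-1)^nJ$. The area formula finishes the proof.
\end{proof}

\section{Existence of properly contracting maps}
In this section we prove the following.

\begin{thm}\label{general}
Let $X$ be a Hadamard manifold of curvature $\le-1$, and let $\Gamma$ be a linear group. Let $j:\Gamma\to\Isom(\HH^n)$ and $\rho:\Gamma\to\Isom(X)$ satisfy $\mu(j(\gamma))-\mu(\rho(\gamma))\to+\infty$. Then $j$ properly dominates $\rho$.
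\end{thm}

\subsection{Extension with obstacles}
Fix $T\ge1$. For $0<a\le1$ set
$$c(a)=\max\Big\{1,\ \sup_{\gamma\in\Gamma}\big([o,\rho(\gamma)o]-a^2e^{-T}[o,j(\gamma)o]\big)\Big\}.$$
By hypothesis only finitely many terms in the supremum are positive, so $c(a)<\infty$. If $a\le a'$, then $aa'\ge a^2$ and $c(a)c(a')\ge c(a)$. Therefore, for all $a,a'\in(0,1]$ and $\gamma,\gamma'\in\Gamma$,
\begin{equation}\label{obs2}
[\rho(\gamma)o,\rho(\gamma')o]\le aa'[j(\gamma)o,j(\gamma')o]+c(a)c(a').
\end{equation}
For $x\in\HH^n$, let $K_x$ be the set of $y\in X$ such that
\begin{equation}\label{obs}
[y,\rho(\gamma)o]\le a[x,j(\gamma)o]+c(a)\qquad\text{for all }\gamma\in\Gamma,\ a\in(0,1].
\end{equation}
It is an intersection of closed balls, so it is compact and convex. We have $K_{j(\gamma)x}=\rho(\gamma)K_x$. The sets $K_x$ are uniformly bounded when $x$ is bounded, and $o\in K_x$ when $d(o,x)\le T$.

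Call a map $f:D\to X$, with $D\subset\HH^n$, \emph{admissible} if it is $1$-Lipschitz and $f(x)\in K_x$ for all $x\in D$.

\begin{lem}\label{kirsz}
Every admissible map extends to an admissible map on $\HH^n$.
\end{lem}
Without the obstacles \eqref{obs}, this is the Kirszbraun--Valentine theorem \cite{Va,LaS}, and we follow the classical minimization argument.

\begin{proof}
It is enough to extend $f:D\to X$ to one more point $x$. Indeed, we can then add a countable dense set one point at a time and pass to the closure.

The value $y=f(x)$ must satisfy $[y,v]\le[x,u]+c$ for all triples $(u,v,c)$ of the two kinds
$$(z,f(z),0)\quad\text{with }z\in D,\qquad\qquad(a\,j(\gamma)o,\ \rho(\gamma)o,\ c(a)).$$
Here $u$ is a vector in the future cone. By compactness it suffices to treat finitely many triples $(u_i,v_i,c_i)$. Let $y$ minimize
$$\max_i\frac{[y,v_i]}{[x,u_i]+c_i},$$
and let $\lambda$ be the minimum. We must show that $\lambda\le1$.

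Write $v_i=\exp_y(d_ie_i)$ with $d_i\ge0$ and $e_i$ a unit vector. The gradient of $[\cdot,v_i]$ at $y$ is $-\sinh(d_i)e_i$. By minimality there are weights $m_i\ge0$, not all zero and supported on the indices achieving the maximum, with $\sum m_i\sinh(d_i)e_i=0$. Put $U=\sum m_iu_i$ and $c=\sum m_ic_i$. By \eqref{reverse},
\begin{equation}\label{low}
\sum m_i\cosh d_i=\lambda([x,U]+c)\ge\lambda(|U|+c).
\end{equation}
The curvature bound gives $\cosh d_i\cosh d_k-\sinh d_i\sinh d_k\langle e_i,e_k\rangle\le[v_i,v_k]$. Summing with weights $m_im_k$, we obtain
$$\Big(\sum m_i\cosh d_i\Big)^2\le\sum_{i,k}m_im_k[v_i,v_k].$$
The difference $[v_i,v_k]-[u_i,u_k]$ is at most $0$ if both triples are of the first kind. It is at most $c_k$ if only the $k$-th is of the second kind, by admissibility. It is at most $c_ic_k$ if both are of the second kind, by \eqref{obs2}. Let $m$ be the total weight of the triples of the first kind. Then $m\le|U|$ by \eqref{reverse}, so
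$$\Big(\sum m_i\cosh d_i\Big)^2\le|U|^2+2mc+c^2\le(|U|+c)^2.$$
Together with \eqref{low}, this gives $\lambda\le1$.
\end{proof}

\subsection{Equivariant extension}
\begin{lem}\label{equiv}
Let $f$ be an equivariant admissible map on a $j(\Gamma)$-invariant set $D$, possibly empty. Let $B$ be a closed ball and $f'$ an admissible extension of $f$ to $D\cup B$. Then $f$ has an equivariant admissible extension $\bar f$ to $D\cup j(\Gamma)B$. If $\Lip(f'|_B)<1$, then we can arrange that $\Lip(\bar f|_B)<1$.
\end{lem}
\begin{proof}
The sets $K_z$ with $z\in B$ are uniformly bounded. So there is a finite set $\Sigma\subset\Gamma$ such that
\begin{equation}\label{auto}
d(y,\rho(\gamma)y')\le d(z,j(\gamma)z')\qquad\text{for all }\gamma\notin\Sigma,\ z,z'\in B,\ y\in K_z,\ y'\in K_{z'}.
\end{equation}
The group $\Gamma_0$ generated by $\Sigma$ is residually finite, by Malcev's theorem. Choose a normal subgroup $N<\Gamma_0$ of finite index $m$ with $N\cap\Sigma\subset\{1\}$, and coset representatives $\gamma_1=1,\gamma_2,\dots,\gamma_m$.

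Put $D_0=D$ and $D_i=D_{i-1}\cup j(N\gamma_i)B$. We extend $f$ successively to an $N$-equivariant admissible map $g$ on each $D_i$. First extend it admissibly from $D_{i-1}$ to $D_{i-1}\cup j(\gamma_i)B$, using $f'$ if $i=1$ and Lemma \ref{kirsz} otherwise. Then set $g(j(\alpha)z)=\rho(\alpha)g(z)$ for $\alpha\in N$ and $z\in j(\gamma_i)B$.

The Lipschitz inequality between $j(\alpha)z$ and a point of $D_{i-1}\cup j(\alpha\gamma_i)B$ holds by $N$-equivariance. Between $j(\alpha)z$ and $j(\alpha')z'$ with $\alpha\ne\alpha'$, it holds by \eqref{auto}, since $\gamma_i^{-1}\alpha^{-1}\alpha'\gamma_i\in N\setminus\{1\}$. These inequalities also show that $g$ is well defined.

Now $g$ is defined on $D_m=D\cup j(\Gamma_0)B$. Let $\bar g(z)$ be the barycenter, with equal weights, of the points $\rho(\gamma_i)^{-1}g(j(\gamma_i)z)$. Then $\bar g$ is $\Gamma_0$-equivariant and $1$-Lipschitz, and it agrees with $f$ on $D$. It is admissible because $K_z$ is convex. Moreover
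$$\Lip(\bar g|_B)\le\frac{m-1+\Lip(f'|_B)}{m}.$$
Finally, put $\bar f(j(\gamma)z)=\rho(\gamma)\bar g(z)$ for $\gamma\in\Gamma$ and $z\in D\cup B$. For $z,z'\in B$, the Lipschitz inequality between $z$ and $j(\gamma)z'$ holds by construction if $\gamma\in\Gamma_0$, and by \eqref{auto} otherwise. For pairs involving a point of $D$, it follows from the $\Gamma$-equivariance of $f$. So $\bar f$ is well defined and admissible.
\end{proof}

\subsection{Proof of Theorem A}
\begin{proof}[Proof of Theorem \ref{general}]
Let $T\ge1$ be an integer. Apply Lemma \ref{equiv} with $D=\emptyset$, $B=B(o,T)$ and $f'\equiv o$. Then apply Lemmas \ref{kirsz} and \ref{equiv} to the balls of radius $T+1,T+2,\dots$ in turn. The result is an equivariant $1$-Lipschitz map $f_T:\HH^n\to X$ with Lipschitz constant $<1$ on $B(o,T)$. Taking $\gamma=1$ and $a$ small in \eqref{obs} shows that $[f_T(x),o]/[x,o]\to0$ as $x\to\infty$. So $f_T$ satisfies condition (2) of Definition \ref{def}.

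Choose weights $w_T>0$ with $\sum w_T=1$ and $\sum w_Td(o,f_T(o))^2<\infty$, and let $f(x)$ be the barycenter of the points $f_T(x)$. The map $f$ is equivariant, and
$$d(x,x')-d(f(x),f(x'))\ge\sum_Tw_T\big(d(x,x')-d(f_T(x),f_T(x'))\big).$$
Every term is non-negative. The $T$-th term gives condition (1) on $B(o,T)$, and the first term gives condition (2).
\end{proof}

\begin{proof}[Proof of Theorem A]
If the action is properly discontinuous, apply Lemma \ref{sign} and Theorem \ref{general}. Conversely, suppose that $j$ properly dominates $\rho$. Then $\mu(\rho(\gamma))\le\mu(j(\gamma))+C$. Since $\Gamma$ is discrete in $G\times G$, it acts properly discontinuously on $\HH^n$ through $j$. By Proposition \ref{fib} it acts properly discontinuously on $G$, and we have the stated fibration.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $n=2$ the fibers of $\pi$ are timelike geodesic circles with finite stabilizers, so $\pi$ descends to a Seifert fibration. In case (2), $\Gamma\backslash G$ is a bundle with compact fiber over the hyperbolic $3$-manifold $j(\Gamma)\backslash\HH^3$. The base is the interior of a compact manifold \cite{Ag,CG}. The bundle is a product along a collar of the boundary, so it extends to the compactification.
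\end{proof}

\section{The volume defect}
In this section $f:\HH^n\to\HH^n$ is any $1$-Lipschitz map, with Jacobian $J$. We measure the volume that it loses near $x$ by
$$\delta(x)=\int_{B(x,10)}(1-J)\,d\!\vol\ \ge0.$$

\subsection{Averaging}
The distance lost by $f$ is not bounded linearly by $\delta$, as one sees by collapsing a small ball. We therefore replace $f$ by an average. In the hyperboloid model, $\int_{B(u,1)}z\,dz=\kappa u$ for a constant $\kappa$. Set
$$Y(u)=\frac1\kappa\int_{B(u,1)}f(z)\,dz,\qquad F(u)=\frac{Y(u)}{|Y(u)|}\in\HH^n.$$
By convexity of balls, $d(F(u),f(u))\le1$. If $f$ is equivariant, so is $F$. The next lemma plays the role of the rigidity estimate of \cite{FJM}.

\begin{lem}\label{mean}
There is a constant $C=C(n)$, and for every $\eta>0$ there is $\delta_0=\delta_0(n,\eta)>0$, such that the following hold whenever $\delta(x),\delta(x')\le\delta_0$.
\begin{enumerate}
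\item On $B(x,4)$, the map $F$ is within distance $\eta$ of an element of $G$.
\item For $u,v\in B(x,4)$ we have $\big|[F(u),F(v)]-[u,v]\big|\le C\delta(x)$.
\item We have $[F(x),F(x')]\le(1+C\delta(x)+C\delta(x'))\,[x,x']$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider a sequence of $1$-Lipschitz maps fixing $x$ for which $\delta(x)\to0$. A subsequence converges uniformly on $B(x,10)$. By weak continuity of Jacobians, the limit has $J=1$ almost everywhere. As it is $1$-Lipschitz, its differential is almost everywhere an orientation preserving isometry. In the ball model the limit is thus $1$-quasiregular, so it is holomorphic if $n=2$ and M\"obius if $n\ge3$ \cite{Re}. Hence it is a smooth local isometry, and so is the restriction of an element of $G$. It follows that when $\delta(x)$ is small, $f$ is uniformly close on $B(x,10)$ to an element of $G$. This proves (1).

Put $B=B(x,5)$ and $\delta=\delta(x)$. By the previous paragraph, $f|_{B(x,10)}$ has degree one over each point of $f(B)$. Let $N^\pm(y)$ count the preimages of $y$ in $B(x,10)$ where $\pm J>0$. Then $N^+-N^-=1$ almost everywhere on $f(B)$. The area formula gives $\int N^-\le\delta$ and
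$$\vol B-\delta\le\int_B|J|\le\int_{f(B)}(1+2N^-)\le\vol f(B)+2\delta.$$
Let $U=\int_Bz\,dz$, $V=\int_Bf(z)\,dz$ and $y=V/|V|$. The function $[y,\cdot]-\cosh5$ is negative exactly on the interior of $B(y,5)$. Using this and $|J|\le1$, we get
$$|V|=\int_B[y,f(z)]\,dz\ge\int_{f(B)}[y,w]\,dw\ge\int_{B(y,5)}[y,w]\,dw-3\delta\cosh5=|U|-3\delta\cosh5.$$
Consequently
$$\iint_{B\times B}\big([z,z']-[f(z),f(z')]\big)\,dz\,dz'=|U|^2-|V|^2\le C\delta.$$
The integrand is non-negative on all of $\HH^n\times\HH^n$. Integrating it over $B(u,1)\times B(v,1)$ shows that $[u,v]-[Y(u),Y(v)]$ is always non-negative, and is at most $C\delta$ for $u,v\in B(x,4)$. In particular $1-C\delta\le|Y(u)|^2\le1$ on $B(x,4)$. Statements (2) and (3) follow.
\end{proof}

\subsection{Broken geodesics}
\begin{lem}\label{chain}
Let $t_0<t_1<\cdots$ be integers and let $y_k\in\HH^n$. Suppose that $\sum e_k<\infty$ and that, for all large $k$,
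$$|d(y_k,y_l)-(t_l-t_k)|\le e_k\qquad\text{for }l=k+1,\ k+2.$$
Then $t_k-d(y_0,y_k)$ is bounded above.
\end{lem}
\begin{proof}
After discarding finitely many terms, the hypothesis holds for all $k$ and the $e_k$ are as small as we like. Put $b_k=d(y_k,y_{k+1})\ge1/2$, and let $\alpha_k$ be the exterior angle of the broken geodesic at $y_k$. The law of cosines reads
$$\cosh d(y_{k-1},y_{k+1})=\cosh(b_{k-1}+b_k)-\sinh b_{k-1}\sinh b_k\,(1-\cos\alpha_k).$$
Since $d(y_{k-1},y_{k+1})\ge b_{k-1}+b_k-2e_{k-1}-e_k$, we get $\alpha_k^2\le C(e_{k-1}+e_k)$.

Put $a_k=d(y_0,y_k)$, and let $\beta_k$ be the exterior angle at $y_k$ of the triangle $y_0y_ky_{k+1}$. Thus $\beta_1=\alpha_1$. If $\beta_k$ is small, the law of cosines gives
\begin{equation}\label{step}
a_{k+1}\ge a_k+b_k-C\beta_k^2\ge a_k+1/4.
\end{equation}
By the law of sines, the angle of this triangle at $y_{k+1}$ is then at most $e^{-1/4}\beta_k$. Hence $\beta_{k+1}\le e^{-1/4}\beta_k+\alpha_{k+1}$. By induction all the $\beta_k$ are small, and $\sum\beta_k^2\le C\sum\alpha_k^2<\infty$. Now sum the first inequality in \eqref{step}.
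\end{proof}

\section{Quotients of finite volume}
We will apply Lemma \ref{chain} to the image under $F$ of a geodesic ray along which $\delta$ is summable.

\subsection{Escaping rays in dimension $n\ge3$}
\begin{prop}\label{ray}
Let $n\ge3$, and let $\Lambda<G$ be discrete, torsion-free and of infinite covolume. There is a unit speed geodesic ray $r$ in $\HH^n$ such that
$$\sup_{x\in\HH^n}\#\{(k,\gamma)\in\mathbb N\times\Lambda:\ d(r(k),\gamma x)\le10\}<\infty.$$
\end{prop}

Let $M=\Lambda\backslash\HH^n$, and fix $\varepsilon<1$ smaller than the Margulis constant. For a maximal elementary subgroup $E<\Lambda$, let $U_E$ be the set of points moved less than $\varepsilon$ by a non-trivial element of $E$. These sets have disjoint closures and form a locally finite family.

Fix $R\ge5$ with the following property. If a triangle, possibly with an ideal vertex, has angle at least $\pi/16$ at $x$, then the opposite side passes within $R-1$ of $x$. Next choose $\varepsilon'\in(0,\varepsilon)$ so that the following holds.
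\begin{itemize}
\item[$(*)$] If $\gamma\in\Lambda\setminus\{1\}$ moves a point of $B(x,R)$ less than $\varepsilon'$, then a non-trivial power of $\gamma$ moves $x$ less than $\varepsilon$.
\end{itemize}
This is possible by a packing argument, since the points $\gamma^kx$ with $0\le k\le1/\varepsilon'$ lie in $B(x,2R+1)$.

Call $E$ \emph{deep} if it is parabolic, or is generated by an element of translation length $<\varepsilon'$. Let $W\subset M$ be the complement of the images of the $U_E$ with $E$ deep. The injectivity radius is at least $\varepsilon'/2$ on $W$.

For $E$ deep, consider the geodesics issuing from its fixed point or, orthogonally, from its axis. Along each of them, the least displacement of $E\setminus\{1\}$ increases continuously and strictly from below $\varepsilon$ to $\infty$. So $\partial U_E$ is a graph over $\R^{n-1}$ or over $\R\times S^{n-2}$. It is connected because $n\ge3$. It follows that $W$ is connected and is the closure of its interior.

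The set $W$ is not compact. Otherwise $M\setminus W$ would consist of finitely many tubes and cusps with compact boundary, and $M$ would have finite volume.

The next lemma says that a geodesic about to enter a deep component can be turned around.

\begin{lem}\label{turn}
There is $L\ge10$ with the following property. Let $v$ be a unit vector based in $W$ whose image $g_Lv$ under the geodesic flow is based outside $W$. Then there is a geodesic loop at the base point of $v$, of length between $10$ and $2L+11$, whose initial and final directions are within angle $\pi/8$ of $v$ and $-v$ respectively.
\end{lem}
\begin{proof}
Lift the trajectory of $v$ to a segment of length $L$ from $x\notin U_E$ to $x'\in U_E$, where $E$ is deep. Let $\gamma\in E\setminus\{1\}$ move $x'$ less than $\varepsilon$. Let $c$ be the fixed point of $E$ in the parabolic case, and the projection of $x$ to the axis otherwise. In the second case $d(x,c)\ge R$ by $(*)$. Let $w$ be the unit vector at $x$ pointing to $c$.

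We claim that $\angle(v,w)<\pi/16$ if $L$ is large. If not, some $x''\in[x',c]$ lies within $R-1$ of $x$, and $d(x',x'')\ge L-R$. In the parabolic case, the upper half-space model gives
$$[x'',\gamma x'']-1=e^{-2d(x',x'')}([x',\gamma x']-1).$$
In the other case, let $z_\perp$ be the component of $z\in\HH^n$ orthogonal to the linear span of the axis. Its Euclidean norm $\|z_\perp\|$ is the hyperbolic sine of the distance to the axis. If $\gamma$ has translation length $\lambda$, then
$$[z,\gamma z]-1=(\cosh\lambda-1)+q(z_\perp),\qquad q(z_\perp)=(\cosh\lambda-1)\|z_\perp\|^2+\tfrac12\|z_\perp-\gamma z_\perp\|^2.$$
We have $x''_\perp=\theta x'_\perp$ with $0\le\theta\le e^{-d(x',x'')}$, and $\|x''_\perp\|\ge\sinh1>1$. So in both cases
$$[x'',\gamma x'']-1\le2e^{2(R-L)}(\cosh\varepsilon-1).$$
For $L$ large, $(*)$ now gives $x\in U_E$. This contradiction proves the claim.

Since $d(x,\gamma x)\le2L+1$, some power $\alpha$ of $\gamma$ has $\ell:=d(x,\alpha x)\in[10,2L+11]$. Put $u(z)=\|z_\perp\|$, or in the parabolic case $u(z)=[z,c]$ with $c$ viewed as a future null vector. The function $u$ is $E$-invariant and sublinear on the future cone. So at distance $s$ from $x$ on the segment $[x,\alpha^{\pm1}x]$ it is at most
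$$\frac{\sinh(\ell-s)+\sinh s}{\sinh\ell}\,u(x).$$
The gradient of $\log u$ at $x$ is $-\coth(d(x,c))\,w$, where $\coth\infty=1$. Differentiating at $s=0$ shows that both segments leave $x$ at an angle from $w$ whose cosine is at least $\tanh(\ell/2)\tanh R\ge\tanh^25$. This angle is less than $\pi/16$. The projection of $[x,\alpha x]$ is the required loop.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ray}]
Let $T^1W$ be the set of unit vectors based in $W$. It is connected and non-compact, and Liouville measure has full support on it. Define $\Phi:T^1W\to T^1W$ by
$$\Phi(v)=\begin{cases}g_Lv&\text{if }g_Lv\in T^1W,\\-v&\text{otherwise.}\end{cases}$$
This is the rejection rule familiar from Hamiltonian Monte Carlo methods. The map $v\mapsto-\Phi(v)$ is a measure preserving involution, so $\Phi$ is a measure preserving bijection.

Fix a small $\eta>0$ and a maximal $\eta$-separated set $\mathcal N\subset T^1W$ for the Sasaki metric. Balls will be open and taken in $T^1W$. Make $\mathcal N$ into a directed graph with an edge $a\to b$ whenever $\Phi(B(a,2\eta))$ meets $B(b,\eta)$. Each vertex has finitely many outgoing edges.

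We claim that the set $\mathcal A$ of vertices reachable from a given vertex is infinite. Suppose not, and let
$$A=\bigcup_{a\in\mathcal A}B(a,\eta),\qquad A^+=\bigcup_{a\in\mathcal A}B(a,2\eta).$$
The $\eta$-balls about $\mathcal N$ cover $T^1W$, so $\Phi(A^+)\subset A$. Hence the open set $A^+\setminus\overline A$ has measure zero and is empty. Thus $A^+=\overline A$ is open and compact, which is impossible.

By K\"onig's lemma there is an infinite directed path $a_0\to a_1\to\cdots$ with distinct vertices. Choose $v_i\in B(a_i,2\eta)$ with $\Phi(v_i)\in B(a_{i+1},\eta)$. Join $v_i$ to $\Phi(v_i)$ by the trajectory of $v_i$ or by the loop of Lemma \ref{turn}. Then move the endpoint by at most $3\eta$ to the base point of $v_{i+1}$.

If $\eta$ is small, the concatenation lifts to a broken geodesic in $\HH^n$ whose sides have lengths in $[9,2L+12]$ and whose exterior angles are at most $\pi/2$. Its vertices $p_i$ form a quasi-geodesic, which lies at bounded Hausdorff distance from a geodesic ray $r$.

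The $a_i$ are distinct and $\eta$-separated. So for any fixed $R'$, a ball of radius $R'$ in $M$ contains the image of $p_i$ for boundedly many $i$. These images lie in $W$, where the injectivity radius is bounded below. Thus $\#\{(i,\gamma):d(p_i,\gamma x)\le R'\}$ is bounded independently of $x$, and the proposition follows.
\end{proof}

\subsection{Crossing collars in dimension $2$}
Let $\Lambda<\PSL(2,\R)$ be discrete and of infinite covolume, possibly with torsion. Fix $\varepsilon<1/2$ smaller than the Margulis constant. Then the elements of $\Lambda$ moving a given point at most $\varepsilon$ generate a cyclic or infinite dihedral group.

For each maximal cyclic subgroup $E<\Lambda$ of order at least $3$, possibly infinite, define $U_E$ as before. If non-empty, it is a disc, a horodisc or a neighbourhood of an axis. The $U_E$ have disjoint closures, and each boundary curve of $E\backslash U_E$ has length at most $2\varepsilon$.

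Call a point \emph{thick} if it lies in no $U_E$. At most one non-trivial element of $\Lambda$ moves a thick point less than $\varepsilon/2$. Indeed, such an element is an involution, and two distinct involutions have hyperbolic product. Call $U_E$ \emph{wide} if it is a neighbourhood of an axis of radius at least $10$.

\begin{lem}\label{ray2}
There are a geodesic ray $r$ whose projection to $\Lambda\backslash\HH^2$ is minimizing, and integers $t_0<t_1<\cdots$, such that the points $x_k=r(t_k)$ have the following properties.
\begin{enumerate}
\item The number of pairs $(k,\gamma)\in\mathbb N\times\Lambda$ with $d(x_k,\gamma x)\le10$ is bounded independently of $x$.
\item Let $l=k+1$ or $k+2$. Either $t_l-t_k\le2$, or $x_k$ and $x_l$ lie in the same wide $U_E$, within distance $5$ of its boundary and on opposite sides of the axis.
\end{enumerate}
\end{lem}
\begin{proof}
As the area is infinite, the complement of the cusp neighbourhoods in $\Lambda\backslash\HH^2$ is not compact. Join a thick point by minimizing segments to a divergent sequence in this complement, and let $r$ be a lift of a limiting ray.

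A minimizing segment with both endpoints on one component of $\partial U_E$ has length at most $2\varepsilon$. So $r$ does not end in a horodisc $U_E$. It does not end in any other $U_E$, since those have bounded quotient. Each visit of $r$ to a set $U_E$ therefore lasts at most $2\varepsilon$, unless $r$ crosses from one side of an axis to the other.

Delete from $\mathbb N$ the integers $t$ for which $r(t)$ lies in a wide $U_E$ at distance $>5$ from the boundary. Let $t_k$ be the remaining integers. During a crossing, the signed distance to the axis is monotone and $1$-Lipschitz. This gives (2).

For (1), fix $x$. By minimality, the relevant times $t_k$ differ from one another by at most $20$. Each $x_k$ is within distance $10$ of a thick point, so for each $k$ a packing argument bounds the number of $\gamma$.
\end{proof}

Now suppose that $\Lambda=j(\Gamma)$, and that $f:\HH^2\to\HH^2$ is $1$-Lipschitz and $(j,\rho)$-equivariant. The estimate below uses the defect only at the two ends of the collar.

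\begin{lem}\label{collar}
Let $z_1=x_k$ and $z_2=x_l$ be as in the second alternative of Lemma \ref{ray2}(2). If $\delta:=\delta(z_1)+\delta(z_2)$ is small enough, then
$$|d(F(z_1),F(z_2))-d(z_1,z_2)|\le C\delta.$$
The constant and the smallness threshold depend only on $\varepsilon$.
\end{lem}
\begin{proof}
Let $j(\gamma)$ generate $E$, with translation length $\lambda<\varepsilon$. Let $a_i\ge5$ be the distance from $z_i$ to the axis, and put $y_i=F(z_i)$. We have
\begin{equation}\label{disp}
[z_i,j(\gamma)z_i]-1=2\cosh^2a_i\,\sinh^2(\lambda/2).
\end{equation}
This number lies between $e^{-10}(\cosh\varepsilon-1)$ and $\cosh\varepsilon-1$.

For $g\in G$ and $z\in\HH^2$, put $\Delta_g(z)=\det(g^{-1}z,z,gz)$. If $g$ is not hyperbolic, then $\Delta_g$ does not change sign. If $g$ is hyperbolic of translation length $\lambda$, and $a$ is the suitably signed distance from $z$ to its axis, then
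$$\Delta_g(z)=2\sinh a\cosh^2a\,\sinh\lambda\,(\cosh\lambda-1).$$
So $\Delta_{j(\gamma)}(z_1)$ and $\Delta_{j(\gamma)}(z_2)$ have opposite signs and are bounded away from zero. By Lemma \ref{mean}(1) and the equivariance of $F$, the numbers $\Delta_{\rho(\gamma)}(y_1)$ and $\Delta_{\rho(\gamma)}(y_2)$ also have opposite signs. Hence $\rho(\gamma)$ is hyperbolic and its axis separates $y_1$ from $y_2$.

Let $a_i'$ be the distance from $y_i$ to this axis, and let $\lambda'=(1-\eta)\lambda$ be the translation length. Since $f$ is $1$-Lipschitz, $\eta\ge0$. We have $\sinh(\lambda/2)/\sinh(\lambda'/2)\ge\lambda/\lambda'\ge1+\eta$. So \eqref{disp} and Lemma \ref{mean}(2) give
$$\cosh a_i'\ge(1-C\delta)(1+\eta)\cosh a_i.$$
Put $P=\cosh a_1\cosh a_2$ and $Q=\sinh a_1\sinh a_2$, and define $P',Q'$ similarly. Then
\begin{equation}\label{PQ}
P'\ge(1-C\delta)(1+2\eta)P,\qquad Q'\ge(1-C\delta)Q.
\end{equation}
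Let $s$ be the signed distance between the projections of $z_1,z_2$ to the axis, and define $s'$ likewise for $y_1,y_2$. For all $m\in\Z$,
$$[z_1,j(\gamma)^mz_2]=P\cosh(s+m\lambda)+Q,\qquad[y_1,\rho(\gamma)^my_2]=P'\cosh(s'+m\lambda')+Q'.$$
By Lemma \ref{mean}(3), the second quantity is at most $1+C\delta$ times the first. The case $m=0$ is the required upper bound.

As $r$ is minimizing, $|s|\le\lambda/2$. After inverting $\gamma$ if necessary, $s\ge0$. Choose $m$ with $-2\le m\lambda\le-1$. By \eqref{PQ} and $Q\le P$,
$$\cosh(s'+m\lambda')\le\cosh(s+m\lambda)+C\delta.$$
Since $s+m\lambda\le-1/2$, it follows that $s'+m\lambda'\ge s+m\lambda-C\delta$, and so $s'\ge s-2\eta-C\delta$. By convexity of $\cosh$, and because $0\le\sinh s\le1$,
$$(1+2\eta)\cosh s'\ge\cosh s'+2\eta\ge\cosh s-C\delta.$$
With \eqref{PQ} this gives $[y_1,y_2]\ge(1-C\delta)[z_1,z_2]$, which is the lower bound.
\end{proof}

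\subsection{Proof of Theorem B}
Let $f$ be given by Theorem A, and let $\mathcal F\subset\HH^n$ be a fundamental domain for $\Lambda=j(\Gamma)$. By Proposition \ref{fib}, and since $\ker j$ is finite, $\Gamma\backslash G$ has finite volume if and only if $1+(-1)^nJ$ is integrable on $\mathcal F$. This holds if $\Lambda$ is a lattice.

Conversely, suppose that it holds and that $\Lambda$ has infinite covolume. If $n$ is even, compose $f$ with a reflection and conjugate $\rho$ accordingly. In all cases we then have
$$\int_{\mathcal F}(1-J)\,d\!\vol<\infty.$$
If $n\ge3$, take $r$ from Proposition \ref{ray} and set $t_k=k$. If $n=2$, take $r$ and $t_k$ from Lemma \ref{ray2}. With $x_k=r(t_k)$,
$$\sum_k\delta(x_k)=\int_{\mathcal F}(1-J(x))\ \#\{(k,\gamma)\in\mathbb N\times\Lambda:d(x_k,\gamma x)\le10\}\ d\!\vol(x)<\infty.$$
By Lemma \ref{mean}(2) and Lemma \ref{collar}, the points $y_k=F(x_k)$ satisfy the hypothesis of Lemma \ref{chain} with
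$$e_k=C\big(\delta(x_k)+\delta(x_{k+1})+\delta(x_{k+2})\big).$$
Since $d(y_k,f(x_k))\le1$, the sequence $d(o,x_k)-d(o,f(x_k))$ is bounded above. This contradicts Definition \ref{def}(2).

So $\Lambda$ is a lattice. It is therefore finitely generated and geometrically finite, and $\Gamma$ is finitely generated. By Selberg's lemma, $\Gamma$ has a torsion-free subgroup of finite index. Theorem \ref{GK} gives a map with Lipschitz constant $<1$ that is equivariant for this subgroup. Averaging over the cosets shows that $j$ strictly dominates $\rho$. \qed

\section{Degenerate surface groups}
We now prove Theorem C. Let $S$ be the surface and $\Gamma=\pi_1(S)$. The representation $\rho$ will act on $\partial\HH^3$ by translations $z\mapsto z+\varphi(\gamma)$, for a homomorphism $\varphi:\Gamma\to\R$. Taking $o$ at height $1$ in the upper half-space, we have
\begin{equation}\label{par}
\mu(\rho(\gamma))=2\operatorname{arcsinh}(|\varphi(\gamma)|/2).
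\end{equation}
We will choose $j$ so that the values of $\varphi$ on short loops at depth $D$ in $j(\Gamma)\backslash\HH^3$ grow slightly more slowly than $e^D$.

\subsection{A Cantor set of Kleinian groups}
We use three results. Let $\mathcal{EL}$ be the space of ending laminations of $S$.
\begin{itemize}
\item[(a)] Sufficiently high powers of two pseudo-Anosov classes with no common power freely generate a free group. Its Gromov boundary embeds continuously and equivariantly in $\mathcal{EL}$ \cite{FM}.
\item[(b)] The ending laminations give an equivariant homeomorphism from the space of conjugacy classes of doubly degenerate representations of $\Gamma$ to the space of ordered pairs of distinct points of $\mathcal{EL}$. The quotient manifolds are homeomorphic to $S\times\R$ and have no cusps. See \cite{BCM} and \cite[Section 6]{LS}.
\item[(c)] If discrete faithful representations converge algebraically to a doubly degenerate one, then their images converge geometrically to its image \cite{Ca}.
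\end{itemize}

Let $A_0$ be a pseudo-Anosov class acting trivially on homology \cite{Th2}. Let $a,b$ be simple closed curves that fill $S$ and have algebraic intersection number $1$. The product of Dehn twists $B_0=T_a^NT_b^{-N}$ is pseudo-Anosov \cite{Th2}. It has a real eigenvalue $e^{h_0}>N^2$ on $H^1(S,\R)$.

The mapping torus of $B_0$ is obtained by $\pm1/N$ surgery on copies of $a$ and $b$ in two different levels of $S\times S^1$. The complement of this link is hyperbolic, since $a$ and $b$ fill. By hyperbolic Dehn filling \cite{Th1}, for large $N$ the mapping torus contains a loop of degree one over the circle with length at most a constant $\ell_0$ independent of $N$. Fix $N$ so large that $h_0>\ell_0$.

Let $A=A_0^m$ and $B=B_0^m$ be as in (a), and represent them by automorphisms of $\Gamma$. Put $h=mh_0$ and $\ell=m\ell_0$. Choose $\varphi\ne0$ with
$$\varphi\circ A=\varphi,\qquad\varphi\circ B=e^h\varphi.$$

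Let $\Omega=\{A,B\}^\Z$, with shift $\sigma$. For $\omega\in\Omega$, define automorphisms $w_k$ by $w_0=1$ and $w_{k+1}=w_k\omega_k$. They form a geodesic line in $\langle A,B\rangle$. By (a) and (b), its two ends determine a doubly degenerate representation $j_\omega$ up to conjugacy. Normalizing three fixed points of elements of $\Gamma$ makes $j_\omega$ a continuous function of $\omega$.

By equivariance there are unique elements $g_k(\omega)\in G$, continuous in $\omega$, with
$$j_\omega\circ w_k=g_k(\omega)\,j_{\sigma^k\omega}\,g_k(\omega)^{-1}.$$
They satisfy $g_{k+l}(\omega)=g_k(\omega)g_l(\sigma^k\omega)$. Put $x_k=g_k(\omega)o$, and let $\bar x_k$ be its image in $M_\omega=j_\omega(\Gamma)\backslash\HH^3$. Set $D_k(\omega)=d(\bar x_0,\bar x_k)$, so that $d(\bar x_k,\bar x_{k+l})=D_l(\sigma^k\omega)$.

For the constant sequence $\mathbf B$, the manifold $M_{\mathbf B}$ is the infinite cyclic cover of the mapping torus of $B_0$. Hence
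\begin{equation}\label{periodic}
D_k(\mathbf B)\le\ell k+C\qquad(k\ge0).
\end{equation}

\begin{lem}\label{geom}
The following hold, with $C$ independent of $\omega$.
\begin{enumerate}
\item For each $R$, only finitely many $\gamma\in\Gamma$ satisfy $\mu(j_\omega(\gamma))\le R$ for some $\omega$.
\item Every point of $M_\omega$ is within distance $C$ of some $\bar x_k$.
\item We have $|k|/C-C\le D_k(\omega)\le C|k|$. For $k,l\ge0$,
$$|D_{k+l}(\omega)-D_k(\omega)-D_l(\sigma^k\omega)|\le C.$$
\item The numbers $E_k=\sup\{|D_k(\omega)-D_k(\omega')|:\omega_i=\omega_i'\text{ for }0\le i<k\}$ satisfy $E_k/k\to0$.
\end{enumerate}
\end{lem}
\begin{proof}
If (1) fails, there are distinct $\gamma_i$ and sequences $\omega^i\to\omega$ such that $j_{\omega^i}(\gamma_i)$ converges. By (c) the limit is some $j_\omega(\gamma)$, so $j_{\omega^i}(\gamma^{-1}\gamma_i)\to1$. J{\o}rgensen's inequality then shows that for large $i$, the element $\gamma^{-1}\gamma_i$ commutes with each generator of $\Gamma$. It is therefore trivial, a contradiction.

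The upper bound $D_k\le C|k|$ follows from compactness of $\Omega$. Suppose $D_k(\omega)\le R$. Then, up to an inner automorphism, $w_k$ sends each generator of $\Gamma$ to an element $\gamma$ with $\mu(j_\omega(\gamma))\le2R+C$. By (1) there are only finitely many possibilities for the mapping class of $w_k$, and hence for $k$. Thus
\begin{equation}\label{far}
D_k(\omega)\to\infty\quad\text{as }|k|\to\infty,\text{ uniformly in }\omega.
\end{equation}

Straightening a fixed triangulation of $S$ gives $j_\omega$-equivariant maps $\tilde S\to\HH^3$ that depend continuously on $\omega$. Apply this to $\sigma^k\omega$ and change the marking by $w_k$. We obtain homotopy equivalences $s_k:S\to M_\omega$ with image within distance $C$ of $\bar x_k$. By compactness of $\Omega$, the maps $s_k$ and $s_{k+1}$ are joined by a geodesic homotopy with tracks of length at most $C$. For homological reasons, $s_k(S)$ meets every proper path joining the two ends of $M_\omega$.

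Let $c$ be the path obtained by joining each $\bar x_k$ to $\bar x_{k+1}$ by a shortest segment. It is proper by \eqref{far}. We claim that it joins the two ends. If both halves went to the same end, we could extend the negative half by a ray from $\bar x_0$ to the other end. For large positive $k$, the surface $s_k(S)$ would miss this ray, and by \eqref{far} it would miss the negative half. This is impossible.

It follows that the homotopies assemble into a proper map $S\times\R\to M_\omega$ of degree $\pm1$. This map is onto, which proves (2).

If $k$ and $l$ are large, then by \eqref{far} the surface $s_k(S)$ misses the parts of $c$ before $\bar x_0$ and after $\bar x_{k+l}$. So it meets every path from $\bar x_0$ to $\bar x_{k+l}$. This proves the displayed inequality in (3), which is trivial when $k$ or $l$ is bounded. Iterating it and using \eqref{far} gives the linear lower bound.

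For (4), fix $L\ge1$. By (1), $D_L$ is a minimum of finitely many continuous functions, so it is uniformly continuous on $\Omega$. By (3),
$$\Big|D_k(\omega)-\sum_{0\le i<\lfloor k/L\rfloor}D_L(\sigma^{iL}\omega)\Big|\le C(k/L+L).$$
If $\omega$ and $\omega'$ agree on $[0,k)$, then corresponding terms of the two sums differ by at most $1$, with a number of exceptions bounded in terms of $L$. So $\limsup E_k/k\le C/L$ for every $L$.
\end{proof}

\subsection{Proof of Theorem C}
We define $\omega$ inductively. Set $\omega_i=A$ for $i<0$, and write
$$H_k=h\cdot\#\{0\le i<k:\omega_i=B\},$$
so that $\varphi\circ w_k=e^{H_k}\varphi$ for all $k\in\Z$. Suppose $k\ge0$ and the $\omega_i$ with $i<k$ have been chosen. Put $\omega_k=B$ if $D_k(\omega')\ge H_k+\sqrt k$ for every $\omega'\in\Omega$ extending these choices. Otherwise put $\omega_k=A$.

Let $j=j_\omega$ and $D_k=D_k(\omega)$. For $k\ge0$ we have
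\begin{equation}\label{rule}
D_k-H_k\ge\sqrt k\ \text{ if }\omega_k=B,\qquad D_k-H_k\le\sqrt k+E_k\ \text{ if }\omega_k=A.
\end{equation}
Given $k\ge0$, let $k'$ be the last index before $k$ with $\omega_{k'}=B$, or $k'=0$ if there is none. Lemma \ref{geom}(3) gives $D_k-H_k\ge\sqrt{k'}+(k-k')/C-C$. Since $H_k=0$ for $k\le0$, we conclude that
\begin{equation}\label{margin}
D_k-H_k\ge\sqrt{|k|}-C\qquad\text{for all }k\in\Z.
\end{equation}

\emph{The action is proper.} Let $\gamma\in\Gamma$ and $t=\mu(j(\gamma))$. Cut $[o,j(\gamma)o]$ into at most $t+1$ segments of length at most $1$. By Lemma \ref{geom}(2), the $i$-th subdivision point is within distance $C$ of some point $j(\gamma_i)x_{k_i}$. We take $(\gamma_i,k_i)=(1,0)$ at the first point and $(\gamma,0)$ at the last.

By Lemma \ref{geom}(3), $|k_{i+1}-k_i|$ is bounded. So $j(\gamma_i^{-1}\gamma_{i+1})$ moves $x_{k_i}$ a bounded distance. By Lemma \ref{geom}(1), the element $w_{k_i}^{-1}(\gamma_i^{-1}\gamma_{i+1})$ lies in a fixed finite set. Therefore
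$$|\varphi(\gamma_i^{-1}\gamma_{i+1})|\le Ce^{H_{k_i}}.$$
Every point of the segment is within $t/2$ of the orbit of $o$, so $D_{k_i}\le t/2+C$. By \eqref{margin} and $D_k\le C|k|$, this gives $H_{k_i}\le t/2-\sqrt t/C+C$. Summing over $i$,
$$|\varphi(\gamma)|\le C(t+1)\,e^{t/2-\sqrt t/C}.$$
By \eqref{par}, $\mu(j(\gamma))-\mu(\rho(\gamma))\to+\infty$. So $\Gamma$ acts properly discontinuously on $G$, by Theorem \ref{general} and Theorem A.

\emph{There is no strict domination.} Suppose that $\omega_k=B$ for all large $k$. Then $H_k/k\to h$, whereas $\limsup D_k/k\le\ell<h$ by \eqref{periodic} and Lemma \ref{geom}(3),(4). This contradicts \eqref{margin}. So $\omega_k=A$ for infinitely many $k\ge0$. Along these indices $H_k/D_k\to1$, by \eqref{rule}, \eqref{margin} and Lemma \ref{geom}.

Fix $\alpha\in\Gamma$ with $\varphi(\alpha)\ne0$. Choose $\tau_k\in\Gamma$ with $d(o,j(\tau_k)x_k)=D_k$, and put $\beta_k=\tau_kw_k(\alpha)\tau_k^{-1}$. Then
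$$\mu(j(\beta_k))\le2D_k+C,\qquad\mu(\rho(\beta_k))\ge2H_k-C.$$
A $(j,\rho)$-equivariant $\lambda$-Lipschitz map gives $\mu(\rho(\beta_k))\le\lambda\,\mu(j(\beta_k))+C$, and this forces $\lambda\ge1$. Finally, there is no $(\rho,j)$-equivariant map at all, since $\rho$ has non-trivial kernel and $j$ acts freely. \qed

\begin{thebibliography}{GKW}
\bibitem[Ag]{Ag} I. Agol, \emph{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.
\bibitem[Be]{Be} Y. Benoist, \emph{Actions propres sur les espaces homog\`enes r\'eductifs}, Ann. of Math. 144 (1996).
\bibitem[BCM]{BCM} J. Brock, R. Canary and Y. Minsky, \emph{The classification of Kleinian surface groups, II: the ending lamination conjecture}, Ann. of Math. 176 (2012).
\bibitem[CG]{CG} D. Calegari and D. Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 19 (2006).
\bibitem[Ca]{Ca} R. Canary, \emph{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology 35 (1996).
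\bibitem[DT]{DT} B. Deroin and N. Tholozan, \emph{Dominating surface group representations by Fuchsian ones}, Int. Math. Res. Not. (2016).
\bibitem[FM]{FM} B. Farb and L. Mosher, \emph{Convex cocompact subgroups of mapping class groups}, Geom. Topol. 6 (2002).
\bibitem[FJM]{FJM} G. Friesecke, R. James and S. M\"uller, \emph{A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity}, Comm. Pure Appl. Math. 55 (2002).
\bibitem[GK]{GK} F. Gu\'eritaud and F. Kassel, \emph{Maximally stretched laminations on geometrically finite hyperbolic manifolds}, Geom. Topol. 21 (2017).
\bibitem[GKW]{GKW} F. Gu\'eritaud, F. Kassel and M. Wolff, \emph{Compact anti-de Sitter 3-manifolds and folded hyperbolic structures on surfaces}, Pacific J. Math. 275 (2015).
\bibitem[Ka1]{Ka1} F. Kassel, \emph{Proper actions on corank-one reductive homogeneous spaces}, J. Lie Theory 18 (2008).
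\bibitem[Ka2]{Ka2} F. Kassel, \emph{Quotients compacts d'espaces homog\`enes r\'eels ou $p$-adiques}, thesis, Universit\'e Paris-Sud, 2009.
\bibitem[KMT]{KMT} F. Kassel, Y. Morita and N. Tholozan, \emph{Compact quotients of homogeneous spaces and homotopy theory of sphere bundles}, arXiv:2601.05857.
\bibitem[KT]{KT} F. Kassel and N. Tholozan, \emph{Sharpness of proper and cocompact actions on reductive homogeneous spaces}, preprint, 2024.
\bibitem[Ko]{Ko} T. Kobayashi, \emph{Criterion for proper actions on homogeneous spaces of reductive groups}, J. Lie Theory 6 (1996).
\bibitem[KR]{KR} R. Kulkarni and F. Raymond, \emph{3-dimensional Lorentz space-forms and Seifert fiber spaces}, J. Differential Geom. 21 (1985).
\bibitem[LL]{LL} G. Lakeland and C. Leininger, \emph{Strict contractions and exotic $\SO_0(d,1)$ quotients}, arXiv:1606.02609.
\bibitem[LaS]{LaS} U. Lang and V. Schroeder, \emph{Kirszbraun's theorem and metric spaces of bounded curvature}, Geom. Funct. Anal. 7 (1997).
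\bibitem[LS]{LS} C. Leininger and S. Schleimer, \emph{Connectivity of the space of ending laminations}, Duke Math. J. 150 (2009).
\bibitem[Re]{Re} Yu. G. Reshetnyak, \emph{Space mappings with bounded distortion}, Transl. Math. Monogr. 73, Amer. Math. Soc., 1989.
\bibitem[Sag]{Sag} N. Sagman, \emph{Almost strict domination and anti-de Sitter 3-manifolds}, arXiv preprint, 2021.
\bibitem[Sal]{Sal} F. Salein, \emph{Vari\'et\'es anti-de Sitter de dimension 3 exotiques}, Ann. Inst. Fourier 50 (2000).
\bibitem[St]{St} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003).
\bibitem[T1]{T1} N. Tholozan, \emph{Dominating surface group representations and deforming closed anti-de Sitter 3-manifolds}, Geom. Topol. 21 (2017).
\bibitem[T2]{T2} N. Tholozan, \emph{The volume of complete anti-de Sitter 3-manifolds}, J. Lie Theory 28 (2018); arXiv:1509.04178.
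\bibitem[Th1]{Th1} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1980.
\bibitem[Th2]{Th2} W. Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988).
\bibitem[Va]{Va} F. A. Valentine, \emph{Contractions in non-Euclidean spaces}, Bull. Amer. Math. Soc. 50 (1944).
\end{thebibliography}
\end{document}
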